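\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\e{\varepsilon}
\allowdisplaybreaks

\begin{document}
\title[Universality in thin rectangles]{Tracy--Widom universality for last passage times in all polynomially thin rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider last passage percolation with general i.i.d.\ weights in an $n\times n^{\alpha}$ rectangle. The weights have all moments and an absolutely continuous component. For every $\alpha<1$ we prove Tracy--Widom fluctuations and convergence to the directed landscape, both in Sepp\"al\"ainen's asymmetric potential and in the corner growth model. The known range was $\alpha<3/7$. The proof is a renormalisation argument. It rests on a sharp total variation estimate for the effect of a local defect on Brownian last passage times, which we derive from the Burke property.
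\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Brief description of the model}
Let $\{\omega_v\}_{v\in\Z^2}$ be i.i.d.\ with mean $\mu$ and variance $\varsigma^2>0$. For $\mathbf u\le\mathbf v$ consider the paths $\mathbf u=v_0,v_1,\dots,v_l=\mathbf v$ with steps in $\{e_1,e_2\}$, and set
\[
G^V_{\mathbf u,\mathbf v}=\max_{\text{paths}}\sum_{i=1}^l\omega_{v_i}\mathbf 1\{v_i-v_{i-1}=e_1\},\qquad
G^C_{\mathbf u,\mathbf v}=\max_{\text{paths}}\sum_{i=0}^l\omega_{v_i}.
\]
We write $G$ for either of them, and $G_{n,m}$ for the passage time from $(0,0)$ to $(n,m)$.

The first model was introduced in \cite{Sep} with Bernoulli weights. In that case it has Tracy--Widom fluctuations \cite{GTW}, and Ciech and Georgiou \cite{CG} used its Burke property to compute its large deviations. The second is the corner growth model, which is solvable for geometric and exponential weights \cite{Joh}. The universality conjecture says that the fluctuations found in these special cases occur for all reasonable weights. It was verified in sufficiently thin rectangles in \cite{BS,BM}, with the following range.

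\begin{theorem}[Bodineau and Martin \cite{BM}]\label{thm:BM}
Suppose that the weights have all moments and $m=\fl{n^\alpha}$ with $0<\alpha<3/7$. Then $(G^C_{n,m}-\mu n-2\varsigma\sqrt{nm})/(\varsigma n^{1/2}m^{-1/6})$ converges in distribution to a GUE Tracy--Widom variable $\chi$.
\end{theorem}

We extend this to every exponent below one. Let $\mathcal L$ be the directed landscape \cite{DOV}, and put $(x,s)_n=(\fl{sn+2xnm^{-1/3}},\fl{sm})$.

\begin{theorem}\label{thm:main}
Suppose that the weights have all moments and that their law has a non-zero absolutely continuous component. Fix $\alpha<1$ and let $n^{1/3}\le m\le n^\alpha$. For $G=G^V$ and for $G=G^C$ the following hold as $n\to\infty$.
\begin{enumerate}[(a)]
\item In distribution, and with convergence of all moments,
\[
\frac{G_{n,m}-\E G_{n,m}}{\varsigma\, n^{1/2}m^{-1/6}}\longrightarrow\chi-\E\chi .
\]
\item There are deterministic linear functions $\lambda_n:\R^2\to\R$ such that
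\[
\frac{G_{(x,s)_n,(y,t)_n}-\lambda_n\big((y,t)_n-(x,s)_n\big)}{\varsigma\, n^{1/2}m^{-1/6}}\longrightarrow\mathcal L(x,s;y,t)
\]
in distribution, uniformly on compact subsets of $\{s<t\}$.
\end{enumerate}
\end{theorem}

In particular $\operatorname{Var}G_{n,m}\sim\varsigma^2\operatorname{Var}(\chi)\,nm^{-1/3}$. The theorem does not reach rectangles with $m$ proportional to $n$, and it does not cover purely singular weights.

\subsection{Universality}
Near the axis each row of weights is close to a Brownian motion \cite{GW}, and Brownian last passage times are GUE eigenvalues \cite{Bar,GTW}. This explains the universal form of the shape function there \cite{Mar}. The proofs in \cite{BS,BM} couple each row to a Brownian motion and add up the errors. The total is of order $m$, which reaches the fluctuation scale $n^{1/2}m^{-1/6}$ at $m=n^{3/7}$. The Lindeberg method gives results of the same type for passage times \cite{Sui} and for polymers \cite{Ran}. Perturbations of TASEP are treated in \cite{QS,DZ2}.

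To go further we improve the coupling one scale at a time. At scale $r$ we represent the model as a Brownian environment with rare defects, each occupying about $r$ rows and a width $r^{2/3}$. A box at scale $\Lambda r$ contains $\Lambda^{5/3}$ possible locations of a defect. The main estimate, Theorem \ref{thm:defect}, says that one defect changes the joint law of the passage times across this box by $\Lambda^{-5/3+o(1)}$ in total variation, provided two linear functionals of the defect vanish. These functionals correspond to the value and the slope of the shape function, and they can be cancelled by the choice of $\lambda_n$. The density of defects therefore grows more slowly than any power of the scale. It starts at a power of $m/n$, so it is still small at scale $m$.

Several ingredients have precedents. Dauvergne and Zhang \cite{DZ2} use the fact that a thin slab acts through very little information, except near branch points of geodesics. Lemma \ref{lem:one} is a version of this fact with the exponent $5/2$. Independence between the two sides of a pair of stationary profiles is used in \cite{BBS}. We also use the melon representation of \cite{DOV} and the Brownian Gibbs property \cite{CH}. The expansion in Lemma \ref{lem:W1} is in the spirit of corrected diffusion approximations \cite{Sie}, and Lemma \ref{lem:reg}(b) resembles the velocity bound of \cite{KKS}.

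\subsection{Structure of the paper}
Section \ref{sec:inv} introduces general environments and derives two exponents from the invariant Brownian model. Section \ref{sec:defect} proves the estimate for one defect. The renormalisation is carried out in Section \ref{sec:RG}. In Section \ref{sec:tune} we choose the centring and prove Theorem \ref{thm:main}. The Appendices contain a deterministic lemma on geodesics and the first step of the coupling.

\subsection{Commonly used notation}
A quantity is \emph{negligible} if it is $O(m^{-p})$ for every $p$. An event holds \emph{w.o.p.}\ if its complement has negligible probability. We write $X\prec Y$ if, for every $\e>0$, $X\le m^\e Y$ up to a negligible error. \emph{Polylogarithmic} means bounded by a fixed power of $\log m$. Statements about all points refer to points within distance $m^{10}$ of the origin. All passage times below have polynomially bounded moments, so negligible events may be ignored in expectations.

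Put $N=\fl{n/m}$. We fix first a small $\theta>0$ and then a large integer $K$, both depending only on $\alpha$. Let $\Lambda$ be the least power of $8$ above $m^{1/(K+2)}$. For $0\le k\le K$ set
\[
r_k=\Lambda^{k+1},\qquad \e_k=\Lambda^{k\theta}N^{-1/1000},\qquad R_k=(\log m)^{3k+3},\qquad\Theta=(\log m)^{10K+50}.
\]
The choice of $\theta$ and $K$ is such that $\e_K\le\Lambda^{-1000}$.

\section{The invariant model}\label{sec:inv}

\subsection{Environments}
An \emph{environment} assigns two functions $X_l^{\rm in},X_l^{\rm out}:\R\to\R$ to each row $l\in\Z$. A path across the \emph{slab} of rows $(i,j]$ is a sequence $x_i\le\dots\le x_j$. Its weight is
\be\label{eq:weight}
\sum_{l=i+1}^j\big[X^{\rm out}_l(x_l)-X_l^{\rm in}(x_{l-1})-(x_l-x_{l-1})-1\big].
\ee
We call $x_l-l$ its \emph{position} at level $l$. Slopes, widths and boxes refer to positions. The maximal weight from position $y$ to position $x$ is $A(y,x)$. We allow $x_l$ to be a one-sided limit, so that geodesics exist. For boundary data $f,g$ put $\langle f,Ag\rangle=\max_{y,x}[f(y)+A(y,x)+g(x)]$.

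In the \emph{Brownian} environment the $X_l^{\rm in}=X_l^{\rm out}$ are independent standard Brownian motions. For the \emph{walk} environment, give the lattice columns width $m/n$. Let $S_l(j)$ be the partial sums of the centred weights of row $l$, divided by $\varsigma\sqrt{n/m}$. For $G^V$ both functions are the linear interpolation of $S_l$. For $G^C$ we take $X^{\rm out}_l=S_l(j)$ and $X^{\rm in}_l=S_l(j-1)$ on column $j$. Then $G$ equals $\varsigma\sqrt{n/m}\,A$ plus an affine function of the displacement. For $b\in\R^2$, let $X^b$ be the walk environment with
\[
b_1+b_2(x_l-x_{l-1}-1)
\]
added to each summand of \eqref{eq:weight}. This only changes the affine function. We always assume $|b|\le N^{-1/15}$.

A \emph{block} consists of $N$ consecutive columns of one row. By Skorokhod embedding, each block of the walk environment can be coupled to a Brownian block so that w.o.p.
\be\label{eq:sk}
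\text{the increments on the two blocks differ by at most }N^{-1/5}.
\ee
Environments are glued block by block, using increments.

The Brownian shape function for $s$ rows is $p_s(\xi)=-(\sqrt{s+\xi}-\sqrt s)^2\approx-\xi^2/4s$. A passage time across $s$ rows is \emph{tame} if $|x-y|\le\Theta s^{2/3}$. An environment is \emph{$(R,T)$-regular} if every tame passage time across $s$ rows, $\Theta^4\le s\le T$, satisfies
\[
|A(y,x)-p_s(x-y)|\le Rs^{1/3}.
\]
We always have $R\le\Theta^{1/2}$, and often just say \emph{regular}.

\begin{lemma}\label{lem:reg}
Let $s\ge\Theta^7$.
\begin{enumerate}[(a)]
\item W.o.p.\ the Brownian environment is $(\log^2m,m^5)$-regular. This remains true if $\Theta$ is replaced by any larger polylogarithmic quantity.
\item In an $(R,s)$-regular environment, take a geodesic across at least $s$ rows with mean slope at most $0.8\,\Theta s^{-1/3}$ in absolute value. Within any $s$ rows its position varies by at most $\Theta s^{2/3}$.
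\item Suppose that on each box of $s$ rows and width $4\Theta s^{2/3}$, an environment coincides with some $(R,s)$-regular environment. Then it is $(R,s)$-regular.
\item Take two $(R,s)$-regular environments and endpoints as in (b). Cut the rows into slabs of between $s/4$ and $s$ rows. The two passage times differ by at most $2Rs^{1/3}$ times the number of slabs in which a tame passage time used by one of the two geodesics differs.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app:reg}. By (b), tame passage times are local functions of a regular environment, and they determine the tame passage times at much larger scales. We use this without further mention.

\subsection{The Burke property}
Take a line $f$ below a line $f'$, where $f$ has the larger drift. Put $q(x)=\sup_{z\le x}[f'(x)-f'(z)-f(x)+f(z)]$. \emph{Swapping} the lines means placing $f+q$ on top of $f'-q$. We use two known facts.
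\begin{itemize}
\item Swapping preserves the passage times across the two lines, for any number of disjoint paths \cite{BBO,DOV,DV2}.
\item If the inputs are independent Brownian motions, so are the outputs, with the drifts exchanged. The variable $q(0)$ is exponential with rate equal to the difference of the drifts. It is independent of the output increments on $(-\infty,0]$. The inverse map is a reflected swap \cite{OY}.
\end{itemize}

Consider a Brownian slab of $T\ge\Lambda^{1/2}$ rows. Fix a polylogarithmic $D\ge\Theta$, and put
\[
I=[y^-,y^+]=[-DT^{2/3},DT^{2/3}],\qquad\kappa=D^2T^{-1/3}.
\]
Let $A^2(y_1,y_2;x_1,x_2)$ be the maximal weight of two disjoint paths, with the targets put in increasing order. Disjoint paths may touch at endpoints of horizontal segments. By the quadrangle inequality, the increments of $A$ and $A^2$ in the targets are nondecreasing in the sources \cite{DZ1}. Define the cost of disjointness
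\[
Q(y_1,y_2)=A(y_1,0)+A(y_2,0)-A^2(y_1,y_2;0,0).
\]
For $y_1\le y_2\le y_3$ we have
\be\label{eq:ultra}
Q(y_1,y_3)=\min\{Q(y_1,y_2),Q(y_2,y_3)\}.
\ee
To see either inequality, take an optimal disjoint pair from two of the sources and a geodesic from the third, and exchange tails where the geodesic first meets the pair.

\begin{lemma}\label{lem:sand}
There are processes $h,\Pi$ and a variable $q$ such that w.o.p., for all sources and all $z$ in $I$,
\begin{gather*}
A(y,z)-A(y,0)\ge h(z),\qquad Q(y^-,y^+)\ge q,\\
A^2(y_1,y_2;0,z)-A^2(y_1,y_2;0,0)\ge\Pi(z).
\end{gather*}
The restriction of $(h,\Pi)$ to $z\ge0$, its restriction to $z\le0$, and $q$ are independent. On each side $h$ is a Brownian motion, and $\Pi$ is the last passage time across two independent Brownian motions over $[0,|z|]$. All drifts are $O(\kappa)$, and $q$ is exponential with rate $O(\kappa)$.

Moreover, w.o.p.\ the increments of all $A(y,\cdot)$ on $I$ lie between those of two Brownian motions with drifts $O(\kappa)$. Moving the targets by at most $d\in[1,\kappa^{-2}]$ changes $A$ and $A^2$ by at most $\sqrt d\log^2m$.
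\end{lemma}

\begin{proof}
Place four Brownian lines under the slab, numbered $1,2,3,4$ downwards. Give them drifts $1-\kappa-T^{-1/3}$, $1-\kappa$, $1+\kappa$ and $1+\kappa+T^{-1/3}$. Swap lines $1$ and $2$ through the slab, and call the result the low pair. Then swap lines $3$ and $4$ through the new slab and through the low pair, and call the result the high pair.

By the first fact, the increments of the one-path and two-path passage times from $-\infty$ on lines $1,2$ can be computed in the low pair alone. This defines $(h,\Pi)$ for $z\ge0$. In the same way the high pair defines $(h,\Pi)$ for $z\le0$.

W.o.p.\ the optimal paths from the low lines to $I$ enter the slab to the left of $I$, and those from the high lines enter to its right. Indeed, the sum of $p_T$ and the linear boundary term is maximal at distance about $2D^2T^{2/3}$. Entering on the wrong side costs at least $cD^4T^{1/3}$, while the fluctuations are $O(D^2T^{1/3})$. For two paths we use $A^2\le A+A$ as the upper bound. For the lower bound we use that $A^2(y,y;x,x)$ is the sum of the two top GUE eigenvalues, whose tails are bounded in \cite{DV1}, and that $A^2(y,y;x,z)\ge A^2(y,y;x,x)+A(y,z)-A(y,x)$ for $z\ge x$. The quadrangle inequality now gives all the bounds on increments.

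Let $q$ be the queue at $0$ in the swap of line $3$ with line $1$. Consider two paths from $-\infty$ to the target $0$, one starting on line $1$ and one on line $3$. Once line $1$ is on top, the first path runs along it. Disjointness then keeps the second path off the top line, which costs exactly $q$. In the original stack the two geodesics enter the slab at some $y_1\le y^-$ and $y_3\ge y^+$, and w.o.p.\ they are disjoint below the slab. Hence $q\le Q(y_1,y_3)\le Q(y^-,y^+)$.

Finally, apply the second fact to the four swaps between the two pairs. The left half of the high pair is independent of $q$. Both are functions of the left halves of the four inputs, so they are independent of the right half of the low pair.
\end{proof}

\subsection{Two exponents}
Put an independent Brownian slab of $T$ rows on top of the first, with passage times $A'$. By rotation, everything above also applies to $A'$. Call $(y,y')\in I^2$ \emph{$a$-relevant} if
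\[
A(y,0)+A'(0,y')\ge\max_{z\in I}\,[A(y,z)+A'(z,y')]-a.
\]
A source is $a$-relevant if it belongs to such a pair.

\begin{lemma}\label{lem:exp}
Let $a\ge1$ and $\delta=a^2T^{-2/3}$. Then
\begin{align}
\P\{\text{some source is $a$-relevant and }Q(y^-,y^+)\le a\}&\prec\delta^2,\label{eq:e2}\\
\P\{Q(y_1,y_2)\le a\text{ for some $a$-relevant sources }y_1\le y_2\}&\prec\delta^{5/2}.\label{eq:e52}
\end{align}
\end{lemma}

\begin{proof}
Let $h'$ be the process that Lemma \ref{lem:sand} provides for $A'$. If some source is relevant, then $h+h'\le a$ on both sides of $0$. Suppose that $Q(y_1,y_2)\le a$. For $z>0$,
\[
A(y_2,z)-A(y_2,0)\ge A^2(y_1,y_2;0,z)-A(y_1,0)-A(y_2,0)\ge\Pi(z)-a.
\]
So if $y_2$ is relevant, then $\Pi+h'\le2a$ on the right. Likewise, if $y_1$ is relevant, then $\Pi+h'\le2a$ on the left.

Restrict these events to $|z|\le\kappa^{-2}$. There the drifts can be removed by Girsanov's theorem and H\"older's inequality, at a cost $m^{o(1)}$. On one side, $\{h+h'\le a\}$ has probability $\prec\delta^{1/2}$. By Pitman's theorem $\Pi$ is the upper of two non-colliding Brownian motions. Three and two Brownian motions avoid collision for time $t$ with probabilities of order $t^{-3/2}$ and $t^{-1/2}$. The Karlin--McGregor formula thus gives $\{\Pi+h'\le2a\}$ probability $\prec\delta$ on one side. Also $\P\{q\le a\}\prec\delta^{1/2}$.

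The two sides and $q$ are independent. This gives $\delta\cdot\delta\cdot\delta^{1/2}$ in \eqref{eq:e52}. In \eqref{eq:e2}, \eqref{eq:ultra} shows that the relevant source $y$ has $Q(y^-,y)\le a$ or $Q(y,y^+)\le a$. This gives $\delta\cdot\delta^{1/2}\cdot\delta^{1/2}$.
\end{proof}

\section{Brownian model: the effect of a local defect}\label{sec:defect}

Let $\cB_T$ be the box of rows $(-T,T]$ and positions $|x|\le\Theta T^{2/3}$. Let $\cG_T$ be the $\sigma$-algebra generated by the environment outside $\cB_T$ and by the tame passage times across $(-T,T]$.

A \emph{defect at scale $r\ge\Lambda$} is a signed measure $\nu$ on environments, with total mass zero and total variation $\|\nu\|\le1$. It is the product of a signed measure on the contents of $\cB_{Cr}$ with Wiener measure outside. We require that $|\nu|$ gives negligible mass to environments that are not $(R,m^5)$-regular. Write $\|\nu\|_T$ for the total variation of $\nu$ on $\cG_T$.

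\begin{theorem}\label{thm:defect}
Let $c_1(\nu),c_2(\nu)$ be defined by \eqref{eq:c} below. For every sufficiently small $\eta>0$ with $1/\eta$ an integer, and $T=\Lambda^{1-\eta}r$,
\[
\|\nu\|_T\prec\Lambda^{C\eta}\big(\Lambda^{-1}|c_1|+\Lambda^{-4/3}|c_2|+\Lambda^{-5/3}\|\nu\|\big),
\]
where $C$ is an absolute constant.
\end{theorem}

We first prove such a bound for Lipschitz functions of a single passage time, and then pass to total variation.

\subsection{The two functionals}\label{sub:c}
In this subsection and in the proof of Lemma \ref{lem:W1} we measure positions in units of $r^{2/3}$ and weights in units of $r^{1/3}$. Let $\mathsf K$ be a Brownian slab on the rows of $\cB_{Cr}$. Let $\mathsf K^\pi$ be this slab with the contents of $\cB_{Cr}$ replaced by $\pi$. For data $g$ at its top, write $\mathsf K^\pi g(x)=\max_{x'}[A(x,x')+g(x')]$, with the maximum taken over tame pairs. In regular environments $\mathsf K^\pi g=\mathsf Kg$ outside a polylogarithmic interval.

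Let $h$ and $g$ be independent Brownian motions, placed below and above the slab. Swap $g$ down through $\mathsf K$. This produces the Brownian motion $\tilde g=\mathsf Kg$ and an independent Brownian slab $\mathsf K^*$. Both this map and its inverse are stationary last passage evolutions. They therefore have range $C\Theta$, up to an event of probability $e^{-\Theta}$. It follows that for a large enough polylogarithmic interval $W=[-w,w]$,
\[
\Phi=\int\nu(d\pi)\ \P\Big\{\max_W(h+\mathsf K^\pi g)\le u\ \Big|\ h,\tilde g\Big\}
\]
is, up to a negligible error, a function of $U$ on $W$ and of the increments of $V$ on $W$, where
\[
U=u-h-\tilde g,\qquad V=h-\tilde g.
\]
These are independent Brownian motions of variance $2$. The purpose of the swap is that outside $W$, the condition $h+\mathsf K^\pi g\le u$ is simply $U\ge0$.

Write $U_\pm=U(\pm w)$ and $v=V(w)-V(-w)$. If $U_-$ exceeds a large power of $\Theta$, the event in $\Phi$ holds w.o.p., and $\nu$ has mass zero. So we may set $\Phi=0$ unless $U_\pm$ and $|v|$ lie in $[0,\Theta^C]$. Define the signed measure $\varphi=dU_-\,\E_{U_-}[\Phi;\,dU_+\,dv]$. It has polylogarithmic support and $\|\varphi\|\prec\|\nu\|$. Put
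\be\label{eq:c}
c_1=\int U_-U_+\,d\varphi,\qquad c_2=\int U_-U_+\,v\,d\varphi .
\ee

\subsection{One passage time}
Return to the slab of Lemma \ref{lem:sand}, and let $J_d=[-d,d]$ with $1\le d\le\kappa^{-2}/2$.

\begin{lemma}\label{lem:gibbs}
There are $\sigma$-algebras $\cF_d$, decreasing in $d$, and events $H_d\in\cF_d$ with the following properties.
\begin{enumerate}[(a)]
\item On $H_d$, up to a negligible conditional probability, the functions $A(y,\cdot)$, $y\in I$, are $\cF_d$-measurable outside $J_d$. They have the same increments on $J_d$, and given $\cF_d$ these form a Brownian bridge whose endpoints differ by at most $2\sqrt d\log^2m$.
\item W.o.p., if $H_d$ fails then $Q(y^-,y^+)\le2\Theta\sqrt d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal A_1\ge\mathcal A_2\ge\cdots$ be the melon of the slab opened at $y^-$. Its lines are non-intersecting Brownian motions, and it has the same passage times as the slab \cite[Section 4]{DOV}. Hence
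\[
A(y,x)=\mathcal A_1(x)+\max_{z\le x}\,[Z_y(z)-\mathcal A_1(z)],\qquad Z_y(x)=A^2(y^-,y;x,x)-\mathcal A_1(x).
\]
Here $Z_y$ is a function of $\mathcal A_2,\mathcal A_3,\dots$, and $Z_{y^-}=\mathcal A_2$. Let $\cF_d$ be generated by the lower lines and by $\mathcal A_1$ outside $J_d$. Let $H_d$ be the event that the endpoint bound in (a) holds and that $Z_y\le A(y,-d)-\Theta\sqrt d$ on $J_d$ for all $y\in I$.

Given $\cF_d$, the line $\mathcal A_1$ on $J_d$ is a bridge conditioned to stay above $\mathcal A_2$. On $H_d$ this conditioning is negligible, and w.o.p.\ none of the running maxima increases on $J_d$. This is (a). Part (b) follows from $A(y,0)-Z_y(0)=Q(y^-,y)$, the last claim of Lemma \ref{lem:sand}, and \eqref{eq:ultra}.
\end{proof}

When there is a slab on each side of a level, $\cF_d$ and $H_d$ refer to both slabs together.

\begin{lemma}\label{lem:W1}
Let $A$ be the passage time across $(-T,T]$, where $t=T/r\ge\Lambda^\eta$. Let $f_0,g_0$ be arbitrary data on an interval of polylogarithmic length in units of $T^{2/3}$. For every $1$-Lipschitz $\phi$,
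\[
\Big|\int\phi(\langle f_0,Ag_0\rangle)\,d\nu\Big|\prec T^{1/3}\big(t^{-1}|c_1|+t^{-4/3}|c_2|+t^{-5/3}\|\nu\|\big).
\]
\end{lemma}

\begin{proof}
Let $h$ and $g$ be the profiles obtained by evolving $f_0$ and $g_0$ to the two sides of the middle slab. W.o.p.\ the passage time is $M=\max(h+\mathsf K^\pi g)$. Put $L=t^{2/3}$. Let $d$ run over the powers of $2$ from a polylogarithmic $d_0\gg w$ up to the largest value $d_1$ allowed in Lemma \ref{lem:gibbs}, so that $L\prec d_1$.

Decompose according to the largest $d$ for which $H_d$ holds. This event lies in $\cF_d$. The value of $M$ does not depend on $\pi$ unless $(h+g)(-d)$ is within $\Theta^C\sqrt d$ of the maximum of $h+g$ outside $J_d$. That event also lies in $\cF_d$, and it forces some source to be $2\Theta^C\sqrt d$-relevant. For $d<d_1$ the event $H_{2d}$ fails. By \eqref{eq:e2}, the part of level $d$ that contributes has probability
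\be\label{eq:pd}
\prec(d/L)^2 .
\ee
For $d=d_1$ this bound is trivial. In the same way, the event that no $H_d$ holds contributes $\prec L^{-2}\|\nu\|$.

Condition on $\cF_d$, so that $h$ and $g$ are independent bridges on $J_d$. Write $M=\max\{M',M''\}$, where $M'$ is the maximum over $J_{d/4}$. On $J_{d/2}$ the law of $g$ has a density with respect to Wiener measure. This density depends only on $g(d/2)-g(-d/2)$ and is at most $e^{C\log^4m}\ll e^{\Theta}$. We may therefore apply the swap of Section \ref{sub:c}. By its locality, neither the density nor $M''$ depends on $\pi$, on $\mathsf K^*$ near $W$, or on the bridges of $h,\tilde g$ in $J_{d/4}$. Condition on everything else. The conditional integral of $\phi(M)$ is then at most $\int|\Gamma(u)|\,du$ in absolute value, where
\[
\Gamma(u)=\E^{\rm bridge}\big[\Phi;\ U\ge0\text{ on }J_{d/4}\setminus W\big].
\]

Let $U_a,U_b$ be the values of $U$ at the ends of $J_{d/4}$, and let $V_*$ be the increment of $V$ across it. We may assume that all three are $\prec\sqrt d$. Let $P_s$ be the heat kernel of variance $2s$, and $P_s^0$ the kernel killed at $0$. With $s=d/4-w$,
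\[
\Gamma(u)=\int\frac{P^0_s(U_a,U_-)\,P^0_s(U_b,U_+)\,P_{2s}(V_*-v)}{P_{d/2}(U_b-U_a)\,P_{d/2}(V_*)}\,d\varphi .
\]
Since $P_s^0(x,y)=2P_s(x)e^{-y^2/4s}\sinh(xy/2s)$, on the support of $\varphi$ we have
\[
P_s^0(U_a,U_-)\approx P_s(U_a)\frac{U_aU_-}{s},\qquad P_{2s}(V_*-v)\approx P_{2s}(V_*)\Big(1+\frac{V_*v}{4s}\Big),
\]
with relative errors $\prec d^{-1}$. The first expansion has no correction of order $d^{-1/2}$, because $\sinh$ is odd. The Gaussian exponentials in the numerator are at most those in the denominator. Hence
\[
\int|\Gamma(u)|\,du\prec\sqrt d\,\big(d^{-3/2}|c_1|+d^{-2}|c_2|+d^{-5/2}\|\nu\|\big).
\]
Multiply by \eqref{eq:pd} and sum over $d$. The result is $\prec L^{-1}|c_1|+L^{-3/2}|c_2|+L^{-2}\|\nu\|$ in units of $r^{1/3}$, which is the claim.
\end{proof}

\subsection{All passage times}
Let $\Lambda^{1/2}\le\rho\le m^{-c}T$ for some $c>0$. Suppose that the rows of $(-T,T]$ outside the \emph{middle slab} $(-\rho,\rho]$ are Brownian. Let $S$ be the family of tame passage times across $(-T,T]$ that start in a given interval of polylogarithmic length in units of $T^{2/3}$. Put $W^+=[-\Theta^{10}\rho^{2/3},\Theta^{10}\rho^{2/3}]$.

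\begin{lemma}\label{lem:one}
Outside an event of the outer rows of probability $\prec(\rho/T)^{5/3}$, these rows determine data $h,g$ on subintervals of $W^+$, and a box $\cB\supseteq\cB_\rho$ of the middle slab with positions in $W^+$, such that the following hold in regular environments.
\begin{enumerate}[(a)]
\item The passage time $M=\langle h,Ag\rangle$ across the middle slab depends only on the contents of $\cB$. The family $S$ depends on these contents only through $M$.
\item Add a reward $u\in[0,\rho^{1/3}]$ to all paths that enter the middle slab in $W^+$. Then $S$ becomes $\Psi(\max\{M,M_0\}+u)$, where $\Psi$ and $M_0$ depend neither on $u$ nor on the contents of $\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A,A'$ now denote the two outer slabs, and take $I$ large enough to contain all geodesics involved. Call $x$ \emph{active} if it is within $\Theta\rho^{1/3}$ of maximising $A(y,\cdot)+A'(\cdot,y')$ for some pair in $S$. By regularity and Lemma \ref{lem:sand}, geodesics enter the middle slab only at active points. A pair with an active point in $W^+$ is $a$-relevant, with $a=\Theta^6\rho^{1/3}$.

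Suppose that $A(y_2,\cdot)-A(y_1,\cdot)$ is not constant on $2W^+$, where $y_1<y_2$. Then the geodesics from $y_1$ and $y_2$ to the left and right ends of $2W^+$ are disjoint. Hence $Q(y_1,y_2)\le a$ by Lemma \ref{lem:sand}. By \eqref{eq:e52}, outside an event of probability $\prec(\rho/T)^{5/3}$, all relevant sources have the same increments $h$ on $2W^+$. Likewise all relevant targets have the same increments $g$. For a relevant pair, the best path entering in $W^+$ thus has weight
\[
A(y,0)+A'(0,y')+M^++u,
\]
where $M^+$ does not depend on the pair.

It remains to separate $\cB$ from its surroundings. The increments of all the functions $A(y,\cdot)+A'(\cdot,y')$ dominate those of one Brownian motion. An interval of length $\Theta^3\rho^{2/3}$ has no active point if, in the next such interval, this motion exceeds its maximum over the first by more than $\Theta\rho^{1/3}$. Disjoint attempts succeed independently, with probability bounded below. So w.o.p.\ $W^+$ contains such a gap on each side of $\cB_\rho$.

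Let $\cB$ extend between the midpoints of the two gaps. Restrict $h$ to the interval between the gaps, and $g$ to the width of $\cB$. Let $M_0$ account for the active points of $W^+$ beyond the gaps. By Lemma \ref{lem:reg}(b), no geodesic that is used crosses the midpoint of a gap. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:smooth}
There is an absolute constant $c>0$ with the following property. Let $T\ge\Lambda$ and $\Lambda^{-c}\le\tau\le\Lambda^{-\eta}$. In a Brownian slab $(-T,T]$, give a reward $u\le\tau T^{1/3}$ to the paths that cross level $0$ in a fixed interval $W'$, of polylogarithmic length at least $1$ in units of $T^{2/3}$. This changes the joint law of the tame passage times and the environment outside $2W'$ by $\prec\tau^c$ in total variation.
\end{lemma}

\begin{proof}
Consider first one passage time $M=\langle f_0,Ag_0\rangle$ across a Brownian slab of $\rho$ rows, with data on a polylogarithmic window. Cut its middle level into intervals of length $\delta\rho^{2/3}$. By \eqref{eq:e2}, the geodesic crosses an interval whose event $H$ fails with probability $\prec\delta^{-1}\delta^2$. For each interval, condition on its $\sigma$-algebra $\cF$. On $H$, the part of the law of $M$ coming from that interval is the law of a bridge maximum restricted to a half-line. Its density has variation $\prec\delta^{-1/2}\rho^{-1/3}$. A shift of $M$ by $\beta\rho^{1/3}$ therefore costs $\prec\delta+\beta\delta^{-3/2}$ in total variation. For $\delta=\beta^{2/5}$ this is of order $\beta^{2/5}$.

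Suppose two variables have this property and differ pathwise by at most $\beta\rho^{1/3}$. Adding a uniform variable on $[0,\beta^{3/4}\rho^{1/3}]$ to both shows that their laws are within $\prec\beta^{1/4}$.

Now take $\rho=\tau^{1/10}T$, and introduce the reward on one interval of length $\rho^{2/3}$ at a time. At each step apply Lemma \ref{lem:one}(a), centred at that interval. Outside an event of probability $\prec(\rho/T)^{5/3}$, only the law of one number $M$ matters. It changes pathwise by at most $u$. Both versions of $M$ have the above property, as we see by conditioning on the upper half of the middle slab. The total cost is
\[
\prec(T/\rho)^{2/3}\big[(\rho/T)^{5/3}+(\tau(T/\rho)^{1/3})^{1/4}\big]\le2\tau^{1/10}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:defect}]
Put $\Lambda_1=\Lambda^\eta$ and $E(t)=t^{-1}|c_1|+t^{-4/3}|c_2|+t^{-5/3}\|\nu\|$. We show that for $\rho\ge\Lambda_1r$,
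\be\label{eq:LY}
\|\nu\|_{\Lambda_1\rho}\prec\Lambda_1^CE(\rho/r)+\Lambda_1^{-5/3}\|\nu\|_\rho .
\ee
Starting from $\|\nu\|_{\Lambda_1r}\le\|\nu\|$, fewer than $1/\eta$ iterations then give the theorem.

Let $F$ be $\cG_{\Lambda_1\rho}$-measurable with $|F|\le1$. Apply Lemma \ref{lem:one} with middle slab $(-2\rho,2\rho]$, and let $\mathcal E$ be its exceptional event. Let $\bar F$ be the average of $F$ over a reward $u$ as in part (b) of that lemma, uniform on $[0,\Lambda_1^{-2/c}\rho^{1/3}]$. Then
\[
\nu(F)=\nu(F-\bar F)+\nu(\bar F\mathbf 1_{\mathcal E})+\nu(\bar F\mathbf 1_{\mathcal E^c}).
\]
Up to negligible events, all integrands are $\cG_\rho$-measurable. On $\cG_\rho$, the measure $\nu$ is the product of Wiener measure on the rows outside $(-\rho,\rho]$ and a signed measure of variation $\|\nu\|_\rho$. Lemma \ref{lem:smooth}, applied to the rows $(-3\rho,-\rho]$, bounds the first term by $\prec\Lambda_1^{-2}\|\nu\|_\rho$. The second term is $\prec\Lambda_1^{-5/3}\|\nu\|_\rho$.

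In the third term condition on everything outside $\cB$. By Lemma \ref{lem:one}(b), $\bar F$ is a function of $M$ with Lipschitz constant $2\Lambda_1^{2/c}\rho^{-1/3}$. Lemma \ref{lem:W1} bounds this term by $\prec\Lambda_1^{2/c}E(\rho/r)$. This proves \eqref{eq:LY}.
\end{proof}

\section{I.i.d.\ model: renormalisation}\label{sec:RG}

A \emph{$k$-cell} is a union of blocks, forming up to rounding a box of $r_k$ rows and width $\Theta r_k^{2/3}$. We tile the plane by the translates of one $k$-cell under a lattice $\Gamma_k$ of translations that preserve the blocks. Successive layers of cells may be staggered. Fix a large constant $q_0$, a power of $2$, and arrange that $\Gamma_{k+1}\subseteq q_0\Gamma_k$. The \emph{colour} of a $k$-cell is its class modulo $q_0\Gamma_k$. For a cell $Z$, let $\cB_Z$ and $\cB_Z^+$ be the concentric boxes that are $3$ and $100$ times larger. For cells of one colour the $\cB_Z^+$ are well separated.

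\begin{definition}
A \emph{$k$-model} consists of a Brownian environment $B$, an environment $X$, and a set $\cD$ of defective $k$-cells, such that:
\begin{enumerate}[(i)]
\item $X=B$ outside $\cD$, and each cell is defective with probability at most $\e_k$;
\item $(X,\cD)$ is a $q_0\Gamma_k$-covariant function of $B$ and of independent uniform variables attached to the cells, with range a bounded number of cells;
\item w.o.p.\ $X$ is $(R_k,r_k)$-regular.
\end{enumerate}
\end{definition}

Among any $\Lambda^{200}$ given cells, w.o.p.\ at most $\log^2m$ are defective. By Lemma \ref{lem:reg}(d), $X$ is therefore w.o.p.\ $(R_k\log^3m,\Lambda^{30}r_k)$-regular.

We attach a defect to a $k$-model as follows. Let $l\ge10$ be such that cells at distance more than $l$ are independent. Let $E_z$ be the event that the cell $z$ is the lexicographically first defective cell within distance $10l$ of itself, and that all those cells are within distance $l$ of $z$. On $E_z$, let $B^z$ equal $X$ on these cells and $B$ elsewhere. Put
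\be\label{eq:nu}
\nu=\sum_z\big[\P\{B^z\in\cdot\,;E_z\}-\P\{B\in\cdot\,;E_z\}\big],
\ee
where $z$ runs over a \emph{period}, that is, a cluster of $q_0^2$ cells containing one of each colour. By Lemma \ref{lem:reg}(c),(d), $\nu$ is a defect at scale $r_k$, and $\|\nu\|\le C\e_k$.

A \emph{$k$-move} changes an environment inside some of the boxes $\cB_Z$ of one colour. We require that w.o.p.\ the environments before and after are $(R_k,6r_k)$-regular, and that they have the same tame passage times across the slabs of $3r_k$ rows containing these boxes. By Lemma \ref{lem:reg}(d), a passage time of mean slope at most $\Theta r_k^{-1/3}/3$ can then change only through the boxes at its two ends, and
\be\label{eq:ends}
\text{a $k$-move changes it by }\prec r_k^{1/3}.
\ee

\begin{proposition}\label{prop:start}
The walk environment $X^b$ can be turned into the environment of a $0$-model by $q_0^2$ $0$-moves. Each of them changes the increments on a block by at most $N^{-1/200}$.
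\end{proposition}

\begin{proposition}\label{prop:step}
Suppose that the defect \eqref{eq:nu} of a $k$-model, $k<K$, satisfies
\be\label{eq:tuned}
|c_1|\prec\Lambda^{-2/3}\e_k,\qquad|c_2|\prec\Lambda^{-1/3}\e_k .
\ee
Then its environment can be turned into that of a $(k+1)$-model by $q_0^2$ $(k+1)$-moves. The construction has range a bounded number of $(k+1)$-cells, and a given box is changed with probability at most $\Lambda^2\e_k$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $\mathsf U$ denote the independent variables in (ii). Assign each period to the $(k+1)$-cell that contains its first block.

\emph{One box.} For a $(k+1)$-cell $Z$, let $E_Z$ be the event that $E_z$ holds for exactly one $z$ assigned to $Z$. Then $\P(E_Z)\le\Lambda^2\e_k$. On $E_Z$ write $B^Z=B^z$. Up to an error $O(\Lambda^4\e_k^2)$ in variation,
\[
\P\{B^Z\in\cdot\,;E_Z\}-\P\{B\in\cdot\,;E_Z\}
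\]
is a sum of $O(\Lambda^{5/3})$ translates of $\nu$. Consider the $\sigma$-algebra generated by the outside of $\cB_Z$ and the tame passage times across the rows of $\cB_Z$. Up to negligible events, it is contained in the corresponding translate of $\cG_T$ from Theorem \ref{thm:defect}. By that theorem and \eqref{eq:tuned}, the difference has variation $\prec\Lambda^{C\eta}\e_k$ on it. Choose $\eta$ with $C\eta<\theta/2$.

Condition on the variables outside $\cB_Z$, and couple the two laws of the passage times maximally. This is a way of resampling $\mathsf U$ in $\cB_Z$, on the event $E_Z$ only, that preserves the law of $\mathsf U$. The new Brownian environment has the same tame passage times as the old $B^Z$, except with probability $\prec\Lambda^{\theta/2}\e_k$. Using only paths inside $\cB_Z^+$, we make the resampling depend only on the variables in $\cB_Z^+$.

We say that $Z$ \emph{fails} if $E_Z$ holds and either the passage times differ, or there is another cluster of defective cells near $\cB_Z^+$ before or after the resampling. The second possibility has probability $O(\Lambda^4\e_k^2)$.

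\emph{All boxes.} Number the colours. For $j=1,\dots,q_0^2$, resample independently in all boxes of colour $j$, and call the resulting variables $\mathsf U^j$. Let $Y^j$ be the Brownian environment of $\mathsf U^j$, altered as in $B^z$ at each $z$ for which $E_z$ holds and which is assigned to a colour greater than $j$. The last $Y^j$ is Brownian, and all of them are w.o.p.\ $(R_{k+1},6r_{k+1})$-regular. Near a cell $Z$ of colour $j$ that does not fail, $Y^{j-1}$ and $Y^j$ differ only in $\cB_Z$ and have the same tame passage times across its rows.

We now define the actual environments $X^j$, together with a \emph{frozen} set outside which $X^j=Y^j$. Let $X^0=X$, and freeze the $(k+1)$-cells in which $X\ne Y^0$. Each has probability $O(\Lambda^4\e_k^2)$ of being frozen. At stage $j$, consider each $Z$ of colour $j$. If $Z$ fails or $\cB_Z^+$ meets the frozen set, leave the environment unchanged there and freeze $\cB_Z^+$. Otherwise copy $Y^j$ into $\cB_Z$. Locally $X^j$ agrees with $X^{j-1}$ or with $Y^j$, so it is regular by Lemma \ref{lem:reg}(c). Hence each stage is a move.

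Let the new set $\cD$ be the final frozen set. Each frozen cell is within a bounded distance of a failure or of an initially frozen cell. This gives (i) with $\e_{k+1}=\Lambda^\theta\e_k$, and we have checked (iii). For (ii), note that each stage consists of independent local kernels that take a product law to a product law. Its time reversal has the same form. The whole history can thus be generated backwards, with bounded range, from the final Brownian environment and fresh uniform variables.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:start}]
Let $Y^j$ have Brownian blocks in the $0$-cells of colours up to $j$, and blocks of $X^b$ in the others. By \eqref{eq:sk} it is w.o.p.\ $(R_0,6r_0)$-regular. Couple $Y^{j-1}$ to $Y^j$ by applying Lemma \ref{lem:block} successively to the at most $\Lambda^2$ blocks of each cell of colour $j$. A cell fails if the conclusion of that lemma fails for one of its blocks. This has probability $\prec\Lambda^2N^{-1/500}\ll\e_0$. Now use the same freezing procedure as above.
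\end{proof}

\section{I.i.d.\ model: the centring and the limit theorem}\label{sec:tune}

It remains to choose $b$ so that \eqref{eq:tuned} holds at every scale. The models of Section \ref{sec:RG} depend on $b$ in a way that we do not control. We therefore express $c_1$ and $c_2$ through mean passage times of the original model with invariant boundary data.

Let $f$ and $g$ be independent Brownian motions with drifts $\sigma$ and $-\sigma$. Restrict $f$ to $[-m^3,m^3]$ and $g$ to $[0,\ell_k]$, where $\ell_k=\Lambda^{100}r_k^{2/3}$. For $T_k=\Lambda^{20}r_k$ rows of the walk environment with $b=0$, define
\[
D_k(\sigma)=T_k^{-1}\Big(\E\langle f,Ag\rangle-\E\max_{[0,\ell_k]}(f+g)\Big).
\]
This function is convex. For $X^b$ the same quantity equals $D_k(\sigma-b_2)+b_1$. For the Brownian environment, by the Burke property, it equals $H(\sigma)=\sigma^2/(1+\sigma)$ up to a negligible error. Summing \eqref{eq:sk} along paths gives
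\be\label{eq:apriori}
|D_k(\sigma)-H(\sigma)|\le N^{-1/6}\qquad\text{for }|\sigma|\le1/2 .
\ee
Put $\Delta_k(\sigma;b)=D_k(\sigma-b_2)+b_1-H(\sigma)$ and $\kappa_k=r_{k+1}^{-1/3}$.

\begin{proposition}\label{prop:test}
Suppose that a $k$-model has been obtained from $X^b$ by Propositions \ref{prop:start} and \ref{prop:step}. There is a number $\gamma$, with $|\gamma|$ and $|\gamma|^{-1}$ polylogarithmic, such that for $i\in\{k,k+1\}$ and $|\sigma|\le3\kappa_k$,
\[
\big|\Delta_i(\sigma;b)-\gamma\,(c_1r_k^{-2/3}+c_2r_k^{-1/3}\sigma)\big|\prec\e_k\big(\sigma^2+\Lambda^{-10}r_k^{-2/3}\big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the moves.} By regularity, the optimal path for $\langle f,Ag\rangle$ has the slope required in \eqref{eq:ends}. The $0$-moves change $\langle f,Ag\rangle$ by at most $\Lambda^2N^{-1/200}\le\e_0$, since they only act through the two ends.

Consider a $j$-move with $1\le j\le k$, and its effect at the bottom end. Let $\hat g$ be the profile of $g$ evolved down to level $Cr_j$. For large $C$ it is independent of which bottom boxes are changed. A box can matter only if it is near a point where $f+\hat g$ is within $a$ of its maximum, for some $a\prec r_j^{1/3}$.

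The expected number of intervals $J$ of length $a^2$ that contain such a point is $\prec1$. Indeed, add to $f$ a trapezoid of height $2a$ on $J$, supported in $3J$. This moves the maximum into $3J$ and has bounded Cameron--Martin norm. By H\"older's inequality, the probability that $J$ contains such a point is $\prec\P\{\text{the maximum is in }3J\}$. Now sum over $J$.

The top end is the same, with $g$ in place of $f$. Together with \eqref{eq:ends}, this shows that all the moves change $\E\langle f,Ag\rangle$ by $\prec\Lambda^2\e_kr_k^{1/3}$. The same argument lets us delete the defects of the $k$-model within $Cr_k$ rows of the ends. After division by $T_i$ these errors are admissible.

\emph{Step 2: linearisation.} The optimal paths stay in a region of at most $\Lambda^{122}$ cells. It contains two separate clusters of defects with probability at most $\Lambda^{244}\e_k^2\le\Lambda^{-700}\e_k$. So, up to an admissible error, $T_i\Delta_i$ is the sum of $\int\langle f,Ag\rangle\,d\nu'$ over the translates $\nu'$ of $\nu$ in this region.

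\emph{Step 3: one layer of translates.} Use the units of Section \ref{sub:c}, in which the drift is $\hat\sigma=\sigma r_k^{1/3}$ and the window has length $\ell\ge\Lambda^{100}$. The profile $h$ below the layer is a Brownian motion with drift $\hat\sigma$.

We replace the requirement that paths end in $[0,\ell]$ by the requirement that they enter this layer in $[0,\ell]$, with $g$ extended to the line. Geodesics move by less than $\Lambda^{22}$. So this makes no difference unless the Brownian motion $h+\tilde g$ has a near-maximiser within $2\Lambda^{22}$ of an end of the window. That has probability $\prec\Lambda^{-39}$, and in that case $\prec\Lambda^{22}$ translates can contribute. The error is $\prec\Lambda^{-17}\e_k$.

The drift multiplies $\varphi$ by the Girsanov factor $e^{\hat\sigma v-2w\hat\sigma^2}$. Let $\tau_0$ be the hitting time of $0$ by $U$. Integrating the distribution function over $u$, the translate at position $x$ contributes
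\[
-\int\P_{U_-}\{\tau_0>x-w\}\,\P_{U_+}\{\tau_0>\ell-x-w\}\,e^{\hat\sigma v-2w\hat\sigma^2}\,d\varphi .
\]
The product of the two probabilities is $U_-U_+/(\pi\sqrt{x(\ell-x)})$, with relative error $\prec1/\min\{x,\ell-x\}$. The arcsine density integrates to one. So the sum over the layer is
\[
-\frac{1}{\text{spacing}}\int U_-U_+e^{\hat\sigma v-2w\hat\sigma^2}\,d\varphi
\]
up to an error $\prec\Lambda^{-17}\e_k$. The integral equals $c_1+\hat\sigma c_2$ up to an error $\prec\e_k\hat\sigma^2$. There is one layer for every $q_0r_k$ rows, which gives the result.
\end{proof}

\begin{lemma}\label{lem:b}
There is a $b$ for which $X^b$ can be turned into a $K$-model by Propositions \ref{prop:start} and \ref{prop:step}.
\end{lemma}

\begin{proof}
Say that $b$ is \emph{matched at $k$} if
\[
\Delta_k(0;b)=0,\qquad\Delta_k(\kappa_k;b)=\Delta_k(-\kappa_k;b).
\]
By convexity and \eqref{eq:apriori}, the slopes of $D_k$ and $H$ near $0$ differ by $O(N^{-1/12})$. Hence a matched $b^{(0)}$ exists at $k=0$. For the same reason, every small $b$ that is matched at some $k$ has $|b|\le CN^{-1/12}$, so Proposition \ref{prop:start} applies to it.

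We construct by induction $b^{(k)}$, matched at $k$, such that $X^{b^{(k)}}$ can be turned into a $k$-model, and such that for $j<k$
\be\label{eq:close}
|b_1^{(k)}-b_1^{(j)}|\prec\e_j\kappa_j^2,\qquad|b_2^{(k)}-b_2^{(j)}|\prec\e_j\kappa_j .
\ee
Given $b^{(k)}$, Proposition \ref{prop:test} and the matching conditions bound $c_1$ and $c_2$. Inserting these bounds in the same proposition gives
\be\label{eq:small}
|\Delta_i(\sigma;b^{(k)})|\prec\e_k\kappa_k(|\sigma|+\kappa_{k+1}),\qquad i\in\{k,k+1\},\quad|\sigma|\le3\kappa_k .
\ee
We also have the identity
\be\label{eq:shift}
\Delta_i(\sigma;b+\beta)=\Delta_i(\sigma-\beta_2;b)+\beta_1+H(\sigma-\beta_2)-H(\sigma).
\ee
For $|\beta_2|\le\kappa_{k+1}$ these show that
\[
\Delta_{k+1}(\kappa_{k+1};b^{(k)}+\beta)-\Delta_{k+1}(-\kappa_{k+1};b^{(k)}+\beta)=-(4+o(1))\kappa_{k+1}\beta_2
\]
up to an error $\prec\e_k\kappa_k\kappa_{k+1}$. By the intermediate value theorem there is a $b^{(k+1)}=b^{(k)}+\beta$ matched at $k+1$, with $|\beta_2|\prec\e_k\kappa_k$ and $|\beta_1|\prec\e_k\kappa_k^2$. The sequence $\e_j\kappa_j$ decreases, so \eqref{eq:close} holds for $b^{(k+1)}$.

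Now run the construction afresh from $X^{b^{(k+1)}}$. For each $j\le k$, \eqref{eq:close}--\eqref{eq:shift} give $|\Delta_j(\sigma;b^{(k+1)})|\prec\e_j\kappa_j^2$ for $|\sigma|\le\kappa_j$. Once the $j$-model is built, Proposition \ref{prop:test} at $\sigma=0$ and $\sigma=\kappa_j$ turns this into \eqref{eq:tuned}. Proposition \ref{prop:step} then builds the $(j+1)$-model. This completes the induction. There are boundedly many steps, so the factors $m^{o(1)}$ do not accumulate to a power.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $b$ from Lemma \ref{lem:b}, and let $(B,X,\cD)$ be the resulting $K$-model. Consider endpoints whose scaled coordinates lie in a compact subset of $\{s<t\}$. By \eqref{eq:ends}, w.o.p.\ the passage times of $X^b$ and $X$ differ by $\prec r_K^{1/3}\le C(m/\Lambda)^{1/3}$. The geodesics of $X$ and $B$ stay in a region of $O(\Lambda^2)$ cells. With probability $1-O(\Lambda^2\e_K)$ none of these cells is defective. So for some $c>0$, with probability at least $1-m^{-c}$,
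\[
|A^{X^b}-A^{B}|\le m^{1/3-c}
\]
for all these endpoints at once.

The Brownian passage times, divided by $m^{1/3}$, converge to $\mathcal L$ uniformly on compact sets \cite{DOV}. Multiplying by $\varsigma\sqrt{n/m}$ gives (b). Since $X$ and $B$ are regular up to scale $m$, we also have $|A^{X^b}-A^B|\prec m^{1/3}$ w.o.p. Hence $m^{-1/3}(A^{X^b}-A^B)\to0$ in every $L^p$. The Brownian passage time is the top eigenvalue of a GUE matrix \cite{Bar,GTW}, which converges to $\chi$ with all moments by the tail bounds of \cite{LR}. This gives (a).
\end{proof}

\appendix
\section{Regular environments}\label{app:reg}

\begin{proof}[Proof of Lemma \ref{lem:reg}]
Part (a) follows from the tail bounds of \cite{LR}, a union bound over a polynomially fine grid, and the modulus of continuity of Brownian motion.

(b) The pointwise minimum and maximum of two paths have the same total weight as the two paths. So the quadrangle inequality holds in every environment. For $\xi>\xi_0=\Theta s^{2/3}$ it gives
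\[
A(0,\xi)-A(0,\xi-0.1\xi_0)\le p_s(\xi_0)-p_s(0.9\xi_0)+2Rs^{1/3},
\]
and symmetrically on the left. Let $\bar p$ be the concave function that equals $p_1$ for slopes up to $0.9\,\Theta s^{-1/3}$ and follows its tangents beyond. Iterate the last bound, and cut long slabs into pieces of at most $s$ rows. For a slab of $S$ rows and mean slope $v$ we get
\[
A\le S\bar p(v)+CR(Ss^{-2/3}+s^{1/3}).
\]
Concatenation gives the matching lower bound when $|v|\le0.9\,\Theta s^{-1/3}$.

Take a piece of the geodesic with $|v|\le0.85\,\Theta s^{-1/3}$, and a subpiece of at least a quarter of its length and at least $s$ rows. Apply the lower bound to the piece, and the upper bound to the subpiece and the remaining parts. By strict concavity the two mean slopes differ by at most $C\sqrt Rs^{-1/3}$. Any $s$ rows are reached after $C\log m$ such steps, and $\sqrt R\log m\ll\Theta$. So the mean slope over any $s$ rows is at most $0.81\,\Theta s^{-1/3}$.

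Repeating this at the scales $s/2,s/4,\dots$ shows that the geodesic stays within $o(\Theta s^{2/3})$ of its chord. Below $\Theta^4$ rows it is confined by monotonicity.

(c) Use induction on the number $S$ of rows. For $S\le\Theta^7$ the claim follows in the same way from monotonicity and the argument above. Suppose that regularity is known up to $S/2$. By the proof of (b) at that scale, a tame geodesic across $S$ rows stays in one of the given boxes. So does the geodesic of the regular environment that agrees with ours on that box. The two passage times are therefore equal.

(d) By (b), a geodesic of one environment crosses each slab between a tame pair of points. Use the same points in the other environment, and then exchange the roles.
\end{proof}

\section{Replacing one block}\label{app:block}

\begin{lemma}\label{lem:block}
Let $Z$ be a $0$-cell. Suppose that the blocks are independent, and that each is either Brownian or a block of $X^b$. Given all the other blocks, a block of $X^b$ in $Z$ can be coupled to a Brownian block so that the following holds, except with probability $\prec N^{-1/500}$. The two blocks give the same tame passage times across the rows of $\cB_Z$, and their increments differ by at most $N^{-1/200}$. The coupling depends only on the blocks in $\cB_Z^+$.
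\end{lemma}

\begin{proof}
\emph{Step 1: corners in the Brownian environment.} Let $l$ be a level in or next to $Z$. Call $x$ an \emph{$a$-corner} at level $l$ if some path through $x$ at this level is within $a$ of optimal, for some tame pair in $\cB_Z^+$.

Let $h$ be the stationary profile of drift $2$ at level $l$, and let $q_l$ be its queue in row $l$. W.o.p.\ its geodesics start to the right of all our sources. By the quadrangle inequality, the increments of every $A(y,\cdot)$ lie between those of row $l$ and those of $h$, up to the linear term in \eqref{eq:weight}. Also, forcing a path to $x$ to enter row $l$ only at $x$ costs at least $q_l(x)$. Let $h'$ and $q'_{l+1}$ be the rotated objects above level $l$.

At an $a$-corner $x$, a Brownian motion built from $h$ and row $l+1$ stays below its value at $x$ plus $a$ on $[x-1,x]$. The same holds on $[x,x+1]$ for a motion built from row $l$ and $h'$. By the Burke property these two events, $q_l(x)$ and $q'_{l+1}(x)$ are independent. Therefore
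\be\label{eq:corner}
\P\{x\text{ is an $a$-corner}\}\prec a^2,\qquad\P\{x\text{ is an $a$-corner},\ q_l(x)\wedge q'_{l+1}(x)\le a\}\prec a^3 .
\ee

\emph{Step 2: reduction to finitely many numbers.} Let the block lie in row $i$, and put $d=N^{-1/100}$. Divide it, along columns, into consecutive intervals $I_1,J_1,I_2,\dots,J_p,I_{p+1}$ with $|I_j|\approx d^2$ and $|J_j|\approx d$. On each $J_j$ couple the two versions as in \eqref{eq:sk}, so that they are within $N^{-1/20}$. Let $\zeta$ consist of both versions on the $J_j$, and of all the other blocks. Let $\xi_j$ be the increment on $I_j$.

Call $J_j$ an \emph{entry} interval if it contains a $d^{0.4}$-corner at level $i-1$, and an \emph{exit} interval if it contains one at level $i$. Here corners are computed with the Brownian version on the $J_j$ and a constant function on the $I_j$. So the labels are functions of $\zeta$.

This environment is within $\prec\sqrt d$ of a fully Brownian one along all paths in $\cB_Z^+$. Each of the two actual versions is within $N^{-1/30}$ of a fully Brownian one. Apply \eqref{eq:corner} at one point of each interval, with $a=Cd^{0.4}$ for the $J_j$ and $a=d^{0.8}$ for the $I_j$. Except with probability $\prec d^{0.2}=N^{-1/500}$ we obtain three facts.
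\begin{enumerate}[(1)]
\item No geodesic enters or leaves row $i$ in an $I_j$.
\item No $J_j$ has both labels, because an entry forces $q_i$ to be small.
\item On an entry interval $q_{i-1}$ is not small. So all passage times from below have there exactly the increments of row $i-1$. On an exit interval the same holds from above, with row $i+1$.
\end{enumerate}

By (3), all entries in $J_j$ are described by one number, the maximum over $J_j$ of $X^{\rm out}_{i-1}-X_i^{\rm in}$. Here row $i$ is normalised to vanish at the left end of the block. Exits are described in the same way. By (1) and (2), the tame passage times are then a function of $\zeta$, of one number for each labelled $J_j$, and of the total increment of the block. This function is the same for both versions.

\emph{Step 3: the coupling.} Up to sign, the number attached to $J_j$ is $\xi_1+\dots+\xi_j$ plus a function of $\zeta$, and the total increment has the same form. The two versions therefore give the same numbers if their vectors $(\xi_j)$ differ by a certain function of $\zeta$. Its coordinates are $O(N^{-1/20})$.

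The $\xi_j$ are independent of $\zeta$. The weights have an absolutely continuous component, so the central limit theorem holds in total variation with the usual rate \cite{BC}. Each $\xi_j$ of the walk is thus within $O((Nd^2)^{-1/2}+|b|)$ of the Gaussian one. The shift costs $O(N^{-1/20}/d)$ in each of the $O(1/d)$ coordinates. A maximal coupling given $\zeta$ therefore fails with probability $O(N^{-3/100})$. When it succeeds, the two blocks differ by $\prec d$.
\end{proof}

\end{document}
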